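\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[margin=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Cmax}{\mathcal{C}_{\max}}

\title[Self-improvement of cut estimates]{Self-improvement of cut estimates and\\ percolation on finite transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that finite vertex-transitive graphs with $n$ vertices have a giant bond percolation cluster at a parameter bounded away from one if and only if their Cheeger constants are at least of order $(\log n)/n$. In particular, diameter $O(n/\log n)$ suffices. This proves a conjecture of Benjamini from 2001, and no bound on the degrees is needed. The main tool turns a bound for the number of nested cuts in an arbitrary graph into a bound for the number of all minimal cuts. It also shows that $p_c<1$ for every infinite graph supporting a pointwise Hardy inequality with some exponent $q>1$.
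\end{abstract}

\maketitle

\section{Introduction}

A basic problem in percolation theory is to decide which graphs have a supercritical phase; see \cite{BS,DGRSY,EST,HST} for infinite graphs and \cite{B,HT,MP} for finite ones. We solve this problem for bond percolation on finite vertex-transitive graphs. For any two vertices $x,y$ of such a graph $G$ we prove that
\begin{equation}\label{e.intro}
\PP_p(x\nleftrightarrow y)\le (1-p)\exp\Bigl(C+C\,\frac{\log n}{n\,h(G)}\Bigr).
\end{equation}
Here $n$ is the number of vertices, $h(G)$ is the Cheeger constant and $C$ is an absolute constant; the notation is explained in Section~\ref{s.notation}. The main result is Theorem~\ref{t.main}. It states that a sequence of such graphs has a cluster of linear size for some fixed $p<1$ precisely when the exponent in \eqref{e.intro} stays bounded.

Transitive graphs satisfy $h(G)\ge 1/(2\diam G)$, so the exponent is bounded whenever
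\begin{equation}\label{e.diam}
\diam G=O(n/\log n).
\end{equation}
Benjamini \cite{B} conjectured in 2001 that \eqref{e.diam} guarantees a supercritical phase. Malon and Pak \cite{MP} verified this for certain Cayley graphs of abelian groups. The best general result known to us is due to Hutchcroft and Tointon \cite{HT}, who assume bounded degrees and $\diam G=O(n/(\log n)^a)$ for a certain universal constant $a$. Their proof uses the Gaussian free field and the structure theory of graphs of polynomial growth. Corollary~\ref{c.benjamini} gives the conjectured value $a=1$, with constants independent of the degree. For unbounded degrees Theorem~\ref{t.main} goes beyond the conjecture, since \eqref{e.diam} is then no longer necessary.

Behind \eqref{e.intro} is a self-improvement property of arbitrary finite graphs, Theorem~\ref{t.self}. Suppose that a nested family of minimal cuts, each with at most $b$ edges, never has more than $\Lambda(b)$ members. Then the number of \emph{all} minimal cuts of size $m$ between two given vertices is at most $K^m$, where $K$ depends only on
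\begin{equation}\label{e.sum}
\sum_{b=1}^\infty \frac{\log\Lambda(b)}{b^2}.
\end{equation}

The proof has parallels with the way Eriksson-Bique, Lehrb\"ack and V\"ah\"akangas \cite{ELV} improve pointwise Hardy inequalities. They encode the desired estimate in an extremal $\alpha$-function, use level sets to find a proto-curve with few gaps, and fill in the gaps, treating separately those close to the boundary. This relates the values of $\alpha$ at different levels. We borrow the extremal function as a bookkeeping device. Here the level is the edge connectivity, the analogue of the proto-curve is a random set of edges, and the gaps are the small cuts that this set misses. Counting cuts by random contraction, and by their traces on packed spanning trees, are ideas of Karger and Stein \cite{K,KS}. The only non-elementary result we quote is the tree packing theorem of Nash-Williams and Tutte.

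For infinite graphs, Benjamini and Schramm \cite{BS} asked whether isoperimetric dimension greater than one implies $p_c<1$. Dimension greater than four was treated in \cite{DGRSY}, and Easo, Severo and Tassion \cite{EST} proved that uniform transience suffices. The question has recently been answered affirmatively; see Hartarsky, Severo and Teixeira \cite{HST}, who revisit the solution and extend it to weighted graphs. Our criterion contains both the result on dimension and the result on uniform transience. The latter hypothesis is a pointwise Hardy inequality with exponent $2$, and we show that any exponent $q>1$ will do.

Section~\ref{s.small} contains two lemmas on nearly minimum cuts, and the self-improvement is carried out in Section~\ref{s.self}. In Section~\ref{s.iso} we prove an isoperimetric inequality that controls \eqref{e.sum} for transitive graphs. These ingredients are combined in Section~\ref{s.main}. Section~\ref{s.applications} deals with infinite graphs and shows that the summability in \eqref{e.sum} cannot be relaxed.

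\section{Notation and auxiliary results}\label{s.notation}

A graph $G=(V,E)$ is connected and has at least two vertices. Multiple edges are allowed and loops are discarded. Graphs are finite except in Section~\ref{s.applications}. We write $\N=\{1,2,\dots\}$. For $A\subset V$, the set of edges with exactly one endpoint in $A$ is denoted by $\partial A$. The Cheeger constant is
\[
h(G)=\min\bigl\{|\partial A|/|A| : 0<|A|\le |V|/2\bigr\}.
\]
If $u\colon V\to\R$ and $e$ is an edge with endpoints $x,y$, then $|\nabla u|(e)=|u(x)-u(y)|$.

A \emph{cut} is a set $\partial A$ with $\emptyset\ne A\ne V$. It determines its two \emph{sides} $A$ and $V\setminus A$, and it \emph{separates} vertices lying on different sides. A \emph{bond} is a cut that contains no other cut. Both sides of a bond induce connected subgraphs. We let $N_m(x,y)$ be the number of bonds with $m$ edges that separate $x$ and $y$.

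Since $\partial(A\triangle B)=\partial A\triangle\partial B$, the cuts and the empty set form a vector space over $\mathbb F_2$. Two consequences will be used repeatedly. First, a cut that is not a bond is a disjoint union of two cuts, and if it separates $x$ and $y$, then so does one of these. Second, a spanning tree $T\subset E$ meets every cut, so the linear map $\Gamma\mapsto\Gamma\cap T$ is injective on this vector space.

For $\lambda\in\N$, we call $G$ \emph{$\lambda$-connected} if every cut has at least $\lambda$ edges. In this case every cut with fewer than $2\lambda$ edges is a bond. The graph obtained by contracting the edges of $W\subset E$ is denoted by $G/W$. Its cuts are exactly the cuts of $G$ disjoint from $W$, and the same is true of bonds.

\begin{lemma}\label{l.tree}
Every $\lambda$-connected graph has a random spanning tree $T$ such that $\PP(e\in T)\le 2/\lambda$ for all $e\in E$.
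\end{lemma}

\begin{proof}
By the theorem of Nash-Williams \cite{NW} and Tutte \cite{T}, a finite $2\lambda$-connected multigraph contains $\lambda$ edge-disjoint spanning trees. Apply this to $G$ with every edge doubled, and choose one of the trees uniformly.
\end{proof}

Under $\PP_p$ each edge is open with probability $p$ and closed otherwise, independently of the other edges. A cluster is a component of the open subgraph, $\Cmax$ is a largest cluster, and $x\leftrightarrow y$ means that $x$ and $y$ lie in the same cluster. A cut is closed if all its edges are closed. If $x\nleftrightarrow y$, then a closed bond separates $x$ and $y$. This gives the Peierls estimate
\begin{equation}\label{e.peierls}
N_m(x,y)\le K^m\ \text{ for all }m\in\N\quad\Longrightarrow\quad \PP_p(x\nleftrightarrow y)\le 2K(1-p).
\end{equation}
Indeed, one sums a geometric series when $K(1-p)\le 1/2$, and otherwise the conclusion is trivial.

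\section{Chains of bonds and small cuts}\label{s.small}

The input of the self-improvement is the following count of nested bonds.

\begin{definition}\label{d.chain}
For $b\in\N$, let $\Lambda_G(b)$ be the largest $L$ for which there are sets $A_1\subsetneq\dots\subsetneq A_L$ such that every $\partial A_i$ is a bond with at most $b$ edges. If there is no such bond, we let $\Lambda_G(b)=1$. We write
\[
S(G)=\sum_{b=1}^\infty\frac{\log\Lambda_G(b)}{b^2}.
\]
\end{definition}

The function $\Lambda_G$ is non-decreasing, and $\Lambda_{G/W}\le\Lambda_G$. When a graph is given as $\lambda$-connected, we call a cut \emph{small} if it has fewer than $17\lambda/16$ edges. Small cuts need not be nested, but the level sets of their average are. This leads to a bound in which the number of vertices does not appear.

\begin{lemma}\label{l.small}
Let $G$ be $\lambda$-connected and let $Q\ge 2\lambda\Lambda_G(2\lambda)$. Then any two vertices are separated by at most $3Q^3$ small cuts. In particular, every edge belongs to at most $3Q^3$ small cuts.
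\end{lemma}

\begin{proof}
Fix $x\neq y$, and let $\mathcal F$ be the family of sets $A$ such that $x\in A$, $y\notin A$ and $\partial A$ is small. We may assume that $\mathcal F\ne\emptyset$. Choose $A\in\mathcal F$ uniformly at random.

\vskip1mm
\textbf{Step 1: Good levels of the average.}
Let $u(z)=\PP(z\in A)$ and $U_t=\{u>t\}$ for $0<t<1$. Each $U_t$ contains $x$ but not $y$, so $|\partial U_t|\ge\lambda$. Since $|\nabla u|(e)\le\PP(e\in\partial A)$, we have
\[
\int_0^1|\partial U_t|\,dt=\sum_{e\in E}|\nabla u|(e)\le\EE|\partial A|\le\frac{17\lambda}{16}.
\]
Hence the set $I=\{t\in(0,1):|\partial U_t|<2\lambda\}$ has measure at least $15/16$. The sets $U_t$ with $t\in I$ are nested and their boundaries are bonds. Thus $F=\bigcup_{t\in I}\partial U_t$ has at most $Q$ elements. Moreover,
\[
\EE|\partial A\cap F|\ge\sum_{e\in F}|\nabla u|(e)\ge\int_I|\partial U_t|\,dt\ge\frac{15\lambda}{16},
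\]
and therefore $\EE|\partial A\setminus F|\le\lambda/8$.

\vskip1mm
\textbf{Step 2: Traces on a spanning tree.}
Let $T$ be the tree of Lemma~\ref{l.tree}, chosen independently of $A$. Step~1 gives $\PP(\partial A\cap T\not\subset F)\le 1/4$. The variable $|\partial A\cap T|-1$ is non-negative and has mean at most $9/8$, so $\PP(|\partial A\cap T|\ge4)\le 3/8$.

Consequently there is a fixed tree $T$ such that, for at least $\frac38|\mathcal F|$ sets $A\in\mathcal F$, the trace $\partial A\cap T$ is a non-empty subset of $F$ with at most three elements. There are at most $Q^3$ such subsets, and the trace determines $A$. Thus $|\mathcal F|\le 3Q^3$.

The last claim follows because a cut contains an edge exactly when it separates its endpoints.
\end{proof}

The second lemma concerns cuts that are almost contained in a prescribed set of edges.

\begin{lemma}\label{l.rank}
Let $G$ be $\lambda$-connected and let $\Pi\subset E$. Suppose that $\Gamma_1,\dots,\Gamma_r$ are cuts, linearly independent over $\mathbb F_2$, with $|\Gamma_i\setminus\Pi|\le\lambda/4$ for every $i$. Then $r\le4|\Pi|/\lambda$.
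\end{lemma}

\begin{proof}
Let $T$ be as in Lemma~\ref{l.tree} and let $J=\{i:\Gamma_i\cap T\subset\Pi\}$. Each index belongs to $J$ with probability at least $1/2$. The traces $\Gamma_i\cap T$, $i\in J$, are linearly independent subsets of $\Pi\cap T$, whence $|J|\le|\Pi\cap T|$. Taking expectations gives $r/2\le 2|\Pi|/\lambda$.
\end{proof}

\section{Self-improvement property for cut estimates}\label{s.self}

Lemma~\ref{l.small} only counts cuts whose size is close to the connectivity. To reach larger bonds we raise the connectivity gradually by contraction. As in \cite{ELV}, the bookkeeping is done by a single extremal function.

\begin{definition}\label{d.alpha}
Fix a graph $G$, vertices $x\ne y$ and $m\in\N$. A set $W\subset E$ is \emph{$\lambda$-admissible} if it meets every cut with fewer than $\lambda$ edges. We let $\alpha(\lambda)$ be the maximum, over all $\lambda$-admissible sets $W$, of the number of bonds that have $m$ edges, separate $x$ and $y$, and are disjoint from $W$.
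\end{definition}

The empty set is $1$-admissible, so $\alpha(1)=N_m(x,y)$.

\begin{theorem}\label{t.self}
Let $G$ be a finite graph and let $K=\exp\bigl(1200(1+S(G))\bigr)$. Then
\[
N_m(x,y)\le K^m
\]
for all vertices $x\ne y$ and all $m\in\N$.
\end{theorem}

\begin{proof}
For $\lambda\in\N$ we write $\lambda'=\lceil17\lambda/16\rceil$ and $Q_\lambda=2\lambda\Lambda_G(2\lambda)$. A cut of a $\lambda$-connected graph is small exactly when it has fewer than $\lambda'$ edges.

\vskip1mm
\textbf{Step 1: Reduction to an inequality between two levels.}
We will show that
\begin{equation}\label{e.rec}
\alpha(\lambda)\le Q_\lambda^{25m/\lambda}\,\alpha(\lambda')\qquad\text{whenever }\lambda'\le m.
\end{equation}
Assume this for now. Let $\lambda_0=1$ and $\lambda_{j+1}=\lambda_j'$, and choose $J$ with $\lambda_J\le m<\lambda_{J+1}$. In a $\lambda_J$-connected contraction of $G$, cuts of size $m$ are small. Hence Lemma~\ref{l.small} gives $\alpha(\lambda_J)\le3Q_{\lambda_J}^3\le Q_{\lambda_J}^{25m/\lambda_J}$, and iteration of \eqref{e.rec} yields
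\[
N_m(x,y)\le\exp\biggl(25m\sum_{j=0}^J\frac{\log Q_{\lambda_j}}{\lambda_j}\biggr).
\]
Since $\sum_{b=2\lambda}^{4\lambda-1}b^{-2}\ge1/(4\lambda)$ and $\Lambda_G$ is non-decreasing,
\[
\frac{\log Q_\lambda}{\lambda}\le4\sum_{b=2\lambda}^{4\lambda-1}\frac{\log(b\Lambda_G(b))}{b^2}.
\]
As $(17/16)^{12}>2$, each $b$ lies in at most $12$ of the intervals $[2\lambda_j,4\lambda_j)$. Also $\sum_b b^{-2}\log b<1$. The sum over $j$ is therefore at most $48(1+S(G))$, and the theorem follows.

It remains to prove \eqref{e.rec}. We may assume that $\alpha(\lambda)>0$. Let $W_*$ attain the maximum defining $\alpha(\lambda)$, and let $\mathcal B$ be the corresponding family of $\alpha(\lambda)$ bonds. The graph $H=G/W_*$ is $\lambda$-connected, and the members of $\mathcal B$ are bonds of $H$. From now on we work in $H$ and write $Q=Q_\lambda$.

\vskip1mm
\textbf{Step 2: The proto-set and its gaps.}
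Let $W_0$ contain each edge of $H$ independently with probability $1-e^{-s}$, where
\[
s=\frac4\lambda\log(3\lambda Q^3).
\]
List the small cuts of $H$ as $\Gamma_1,\dots,\Gamma_N$, and define $W_1,\dots,W_N$ in turn. If $\Gamma_i$ meets $W_{i-1}$, we let $W_i=W_{i-1}$. Otherwise we call $\Gamma_i$ a \emph{gap}, choose $e_i\in\Gamma_i$ uniformly at random, and let $W_i=W_{i-1}\cup\{e_i\}$.

The final set $W=W_N$ meets every small cut of $H$, so $W_*\cup W$ is $\lambda'$-admissible. At most $\alpha(\lambda')$ members of $\mathcal B$ can then be disjoint from $W$. Hence
\begin{equation}\label{e.expect}
\sum_{\Pi\in\mathcal B}\PP(W\cap\Pi=\emptyset)\le\alpha(\lambda').
\end{equation}

\vskip1mm
\textbf{Step 3: The cost of avoiding a given bond.}
Fix $\Pi\in\mathcal B$. Since $\Pi$ is a bond and $|\Gamma_i|<\lambda'\le|\Pi|$, none of the cuts $\Gamma_i$ is contained in $\Pi$. We may thus run a modified procedure, with law $\PP'$, in which the edges of $\Pi$ are left out of $W_0$ and each $e_i$ is uniform in $\Gamma_i\setminus\Pi$.

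An outcome of either procedure consists of $W_0$ and the edges chosen at the gaps. The outcomes of the modified procedure are exactly those of the original one for which $W\cap\Pi=\emptyset$. Comparing their probabilities, we obtain
\[
\PP(W\cap\Pi=\emptyset)=e^{-sm}\,\EE'\biggl[\,\prod_{\Gamma_i\text{ is a gap}}\frac{|\Gamma_i\setminus\Pi|}{|\Gamma_i|}\biggr].
\]
Every factor is at least $1/(2\lambda)$, and it equals one if $\Gamma_i\cap\Pi=\emptyset$. Let $Z$ be the number of gaps that meet $\Pi$. By Jensen's inequality,
\begin{equation}\label{e.cost}
\PP(W\cap\Pi=\emptyset)\ge e^{-sm}(2\lambda)^{-\EE'Z}.
\end{equation}

\vskip1mm
\textbf{Step 4: Counting the gaps that meet $\Pi$.}
These are of two kinds.

\vskip1mm
\textbf{Case 1: Gaps with $|\Gamma_i\setminus\Pi|>\lambda/4$.}
A gap is disjoint from $W_0$. For a given cut of the present kind, this has $\PP'$-probability at most $e^{-s\lambda/4}=1/(3\lambda Q^3)$. By Lemma~\ref{l.small}, at most $3mQ^3$ small cuts meet $\Pi$. These gaps thus contribute at most $m/\lambda$ to $\EE'Z$.

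\vskip1mm
\textbf{Case 2: Gaps with $|\Gamma_i\setminus\Pi|\le\lambda/4$.}
If $\Gamma_i$ is a gap, then $e_i$ belongs to $\Gamma_i$ and to no later gap. In every outcome the gaps are therefore linearly independent. By Lemma~\ref{l.rank}, at most $4m/\lambda$ of them are of the present kind.

\vskip1mm
Altogether $\EE'Z\le5m/\lambda$. Since $2\lambda\le Q$ and $3\lambda Q^3\le Q^5$, inequality \eqref{e.cost} gives $\PP(W\cap\Pi=\emptyset)\ge Q^{-25m/\lambda}$. Inserting this into \eqref{e.expect} proves \eqref{e.rec}.
\end{proof}

\begin{remark}
All bonds in a chain separate a common pair of vertices. Hence a bound $N_m\le K^m$ for all pairs implies $\Lambda_G(b)\le bK^b$. Thus boundedness of the numbers $2^{-j}\log\Lambda_G(2^j)$ is necessary for an exponential bound on $N_m$, and by Theorem~\ref{t.self} their summability is sufficient.
\end{remark}

\section{Isoperimetric inequalities in transitive graphs}\label{s.iso}

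A graph is \emph{transitive} if its automorphisms act transitively on the vertices. We show that in such a graph every cut much smaller than $|V|h(G)$ has a side of polynomial size. Closely related results, formulated in terms of the diameter or of a ring-like structure, are due to DeVos and Mohar \cite{DM}, Benjamini, Finucane and Tessera \cite{BFT}, and Tessera and Tointon \cite{TT}. We need a version that involves the Cheeger constant and is uniform in the degree, so we give a direct proof.

The first lemma rests on the observation, also used in \cite{BFT}, that branching at every scale forces superlinear growth. Balls $B(z,r)$ are open, and a geodesic is an isometric embedding of an interval.

\begin{lemma}\label{l.growth}
Let $(X,d)$ be a compact geodesic space of diameter $D$, and let $V\subset X$ have $n$ points. Assume that every point of $X$ is within distance $1/2$ of $V$, and that the isometries of $X$ preserving $V$ act transitively on $V$. Write $\mu(B)=|B\cap V|$, and let $1\le R\le D$. Then at least one of the following holds:
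\begin{itemize}
\item[(a)] $\mu(B(z,R))\ge(R/80)^{60/59}$ for all $z\in X$;
\item[(b)] $\mu(B(z,r))\ge nr/(80D)$ for all $z\in X$ and $R\le r\le D$.
\end{itemize}
\end{lemma}

\begin{proof}
The assumptions imply that
\begin{equation}\label{e.move}
\mu(B(z',r+1))\ge\mu(B(z,r))\qquad\text{for all }z,z'\in X\text{ and }r>0.
\end{equation}
Let $f(t)=\min_{z}\mu(B(z,t/2))$. We say that a scale $t\ge4$ is \emph{thin} if, for every geodesic $\gamma\colon[-5t,5t]\to X$, every point $z$ with $d(z,\gamma(0))\le5t$ is within distance $t$ of the image of $\gamma$.

\vskip1mm
\textbf{Step 1: If $t\ge4$ is not thin, then $f(23t/2)\ge12f(t)$.}
Let $\gamma$ and $z$ violate thinness. The point $z$ and the eleven points $\gamma(jt)$, $|j|\le5$, have mutual distances at least $t$. The balls of radius $t/2$ around them are disjoint and lie in $B(\gamma(0),11t/2)$. The claim follows from \eqref{e.move}, since $11t/2+1\le23t/4$.

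\vskip1mm
\textbf{Step 2: If $t$ is thin and $20t\le R$, then (b) holds.}
Fix a geodesic $\eta\colon[-5t,5t]\to X$ and let $o=\eta(0)$. By thinness, each point at distance $5t$ from $o$ is within $2t$ of $\eta(5t)$ or of $\eta(-5t)$. Let $\mathcal G_\pm$ consist of the geodesics $\gamma\colon[0,L]\to X$ with $L\ge5t$, $\gamma(0)=o$ and $d(\gamma(5t),\eta(\pm5t))\le2t$. Every point outside $B(o,5t)$ is the endpoint of a member of $\mathcal G_+\cup\mathcal G_-$. By compactness, $\mathcal G_\pm$ has a longest member $\gamma_\pm$.

Let $\gamma\in\mathcal G_+$ have length $L$, and let $J\ge5$ be the least integer with $(J+5)t>L$. We claim that
\[
d(\gamma(jt),\gamma_+(jt))\le4t\qquad\text{for }j=5,\dots,J.
\]
This is clear for $j=5$. Suppose that it holds for some $j<J$. Then $\gamma_+$ is defined on $[(j-5)t,(j+5)t]$, and $\gamma((j+1)t)$ is within $5t$ of $\gamma_+(jt)$. By thinness, $\gamma((j+1)t)$ is within $t$ of some point $\gamma_+(s)$. Comparing distances from $o$ gives $|s-(j+1)t|\le t$, and the claim follows for $j+1$.

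In particular $d(\gamma(L),\gamma_+(Jt))<9t$, and the same argument applies to $\mathcal G_-$. So $X$ is covered by the balls of radius $9t$ centred at $o$ and at the points $\gamma_\pm(jt)$ with $j\ge5$. There are at most $2D/t$ such balls. One of them has measure at least $nt/(2D)$, and \eqref{e.move} gives $f(20t)\ge nt/(2D)$.

Now let $z\in X$ and $R\le r\le D$. There is a geodesic of length $r/2$ starting at $z$. Along it we can centre at least $r/(40t)$ disjoint balls of radius $10t$, all contained in $B(z,r)$. This proves (b).

\vskip1mm
\textbf{Step 3: Conclusion.}
Let $t_j=4(23/2)^j$, and let $i\ge0$ be the least index with $t_i>R/20$. If some $t_j$ with $j<i$ is thin, then Step~2 applies. Otherwise $\mu(B(z,R))\ge12^i$ for all $z$. For $i=0$ this holds because $R\ge1$, and for $i\ge1$ it follows from Step~1, since $f(4)\ge1$ and $t_i/2\le R$. As $12^{59}>(23/2)^{60}$, we have $12^i\ge(t_i/4)^{60/59}$, which gives (a).
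\end{proof}

We apply Lemma~\ref{l.growth} to a metric built from the cut itself. Let $G$ be transitive with $n$ vertices, let $A\subset V$ satisfy $0<|A|\le n/2$, and write $a=|A|$ and $b=|\partial A|$. For a uniformly random automorphism $\varphi$, define
\[
\sigma(x,y)=\PP\bigl(\partial(\varphi A)\text{ separates }x\text{ and }y\bigr).
\]
This is an automorphism-invariant pseudometric on $V$. For an edge $e$ with endpoints $x,y$ we write $\sigma(e)=\sigma(x,y)$. Then, for all $e\in E$ and $x\in V$,
\begin{equation}\label{e.sigma}
\sum_{e'\in E}\sigma(e')=b,\qquad\sigma(e)\le\frac{2b}n,\qquad\max_{y\in V}\sigma(x,y)\ge\frac an.
\end{equation}
The first relation is clear. The second holds because $\varphi^{-1}x$ is uniform in $V$ and the edges of $\partial A$ have at most $2b$ endpoints. The third holds because every translate of $\partial A$ separates $x$ from at least $a$ vertices. From \eqref{e.sigma} and the triangle inequality we recover the classical bound (cf.\ \cite{BaSz})
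\begin{equation}\label{e.cheeger}
h(G)\ge\frac1{2\diam G}.
\end{equation}

\begin{lemma}\label{l.iso}
Let $G$ be a transitive graph with $n$ vertices, and let $0<|A|\le n/2$. If $|\partial A|\le10^{-6}nh(G)$, then $|A|\le(1000\,|\partial A|)^{60}$.
\end{lemma}

\begin{proof}
We keep the notation above and put $R=a/(6b)$. We may assume that $R\ge1$. Let $(X,d)$ be the geodesic space obtained by turning each edge $e$ into a segment of length
\[
\ell(e)=\max\Bigl\{\frac{n\sigma(e)}{2b},\frac1{|E|}\Bigr\}.
\]
By \eqref{e.sigma}, we have $\ell(e)\le1$ and $\sum_e\ell(e)\le n/2+1\le n$. Automorphisms of $G$ extend to isometries of $X$. For vertices $x,y$ we have $d(x,y)\ge n\sigma(x,y)/(2b)$, so the diameter $D$ of $X$ is at least $3R$. Hence Lemma~\ref{l.growth} applies.

Fix $x\in V$. If $y\in V\cap B(x,R)$, then $\sigma(x,y)\le a/n$, and so
\[
\PP(x,y\in\varphi A)=\frac an-\frac{\sigma(x,y)}2\ge\frac a{2n}.
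\]
The sum of $\PP(x,y\in\varphi A)$ over all $y\in V$ equals $a^2/n$. Therefore $\mu(B(x,R))\le2a$. If alternative (a) holds, then $(a/(480b))^{60/59}\le2a$, and thus $a\le(960b)^{60}$, as required.

Suppose that (b) holds. Taking $r=R$ gives $D\ge n/(960b)$. Taking $r=D/3$ shows that every ball of radius $D/3$ contains at least $n/240$ vertices. Choose $z,z'\in X$ at distance $D$, and let $U_r=V\cap B(z,r)$ for $D/3<r<2D/3$. Both $U_r$ and $V\setminus U_r$ have at least $n/240$ elements. Hence
\[
\frac D3\cdot\frac{nh(G)}{240}\le\int_{D/3}^{2D/3}|\partial U_r|\,dr\le\sum_{e\in E}\ell(e)\le n.
\]
It follows that $nh(G)\le720\cdot960\,b<10^6b$, contrary to the assumption.
\end{proof}

\section{Percolation on finite transitive graphs}\label{s.main}

Combining the two preceding sections gives the following estimate, which contains \eqref{e.intro}.

\begin{lemma}\label{l.two}
There is an absolute constant $C$ with the following property. If $G$ is a transitive graph with $n$ vertices and
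\[
K\ge\exp\Bigl(C+C\,\frac{\log n}{nh(G)}\Bigr),
\]
then $N_m(x,y)\le K^m$ and $\PP_p(x\nleftrightarrow y)\le2K(1-p)$ for all $x\ne y$, $m\in\N$ and $p\in[0,1]$.
\end{lemma}

\begin{proof}
Let $b_0=10^{-6}nh(G)$. The sets in a chain have distinct cardinalities. Thus $\Lambda_G(b)\le n$ for all $b$. Lemma~\ref{l.iso}, applied to the smaller side of each bond, gives $\Lambda_G(b)\le2(1000b)^{60}$ for $b\le b_0$. Consequently
\[
S(G)\le\sum_{b=1}^\infty\frac{\log\bigl(2(1000b)^{60}\bigr)}{b^2}+\frac{2\log n}{b_0}.
\]
It remains to apply Theorem~\ref{t.self} and \eqref{e.peierls}.
\end{proof}

We are now in a position to characterize the existence of a supercritical phase.

\begin{theorem}\label{t.main}
Let $G_k$ be finite transitive graphs with $n_k\to\infty$ vertices, and let $h_k=h(G_k)$.
\begin{itemize}
\item[(i)] Suppose that $\log n_k\le Mn_kh_k$ for all $k$, and let $K=e^{C(1+M)}$ with $C$ as in Lemma~\ref{l.two}. Then, for every $p\in[0,1]$,
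\[
\lim_{k\to\infty}\PP_p\bigl(|\Cmax|\ge(1-11K(1-p))\,n_k\bigr)=1.
\]
\item[(ii)] Suppose that $n_kh_k/\log n_k\to0$. Then, for every $p<1$, we have $|\Cmax|/n_k\to0$ in $\PP_p$-probability.
\end{itemize}
In particular, there exist $p<1$ and $\theta>0$ with $\liminf_k\PP_p(|\Cmax|\ge\theta n_k)>0$ if and only if $\inf_k n_kh_k/\log n_k>0$.
\end{theorem}

\begin{proof}
The last assertion follows from (i), and from (ii) applied to a subsequence. We omit the index $k$ below.

\vskip1mm
\textbf{Step 1: Proof of (i).}
Let $\eta=K(1-p)$. We may assume that $0<\eta\le1/2$. Fix $m\in\N$, and call a bond \emph{short} if it has at most $m$ edges. Since $nh\to\infty$, Lemma~\ref{l.iso} shows that for large $k$ every short bond has a side with at most $(1000m)^{60}<n/2$ vertices. We call this side its interior. Let $Y_1$ be the number of vertices lying in the interior of some closed short bond.

A short bond separates each interior vertex from at least $n/2$ vertices. By Lemma~\ref{l.two} and double counting, a given vertex is therefore interior to at most $2K^j$ short bonds of size $j$. This gives $\EE Y_1\le4\eta n$.

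It also shows that the event that a given vertex is counted in $Y_1$ depends on a bounded number of edges, with a bound in terms of $m$ and $K$. Conversely, each edge lies in at most $\sum_{j\le m}K^j$ short bonds, and so it is relevant to a bounded number of vertices. Thus each of these $n$ events is independent of all but boundedly many of the others, and the variance of $Y_1$ is $O(n)$. By Chebyshev's inequality, $\PP_p(Y_1>5\eta n)\to0$.

Let $Y_2$ be the number of ordered pairs of vertices separated by a closed bond that is not short. Then $\EE Y_2\le2\eta^{m+1}n^2$, so $\PP_p(Y_2>\eta n^2)\le2^{1-m}$. Counting connected pairs gives
\[
n|\Cmax|\ge|\{(x,y):x\leftrightarrow y\}|\ge n^2-2nY_1-Y_2.
\]
Hence $\limsup_k\PP_p(|\Cmax|<(1-11\eta)n)\le2^{1-m}$. Letting $m\to\infty$ proves (i).

\vskip1mm
\textbf{Step 2: Proof of (ii).}
Let $A$ attain the Cheeger constant, and let $a$, $b$ and $\sigma$ be as in \eqref{e.sigma}. Then $b\le nh/2=o(\log n)$ and $a\ge1/h$. Put $\delta=n^{-1/2}$, and let $k$ be so large that $2b/n\le\delta$.

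Suppose that $\sigma(x,y)\ge\delta$. Take a maximal family of pairwise disjoint translates of $\partial A$ that separate $x$ and $y$, and let $N$ be its size. Every translate separating $x$ and $y$ contains one of the $Nb$ edges of this family. By \eqref{e.sigma}, it follows that $\delta\le Nb\cdot2b/n$. Since $(1-p)^b=n^{-o(1)}$, we obtain
\[
\PP_p(x\leftrightarrow y)\le\bigl(1-(1-p)^b\bigr)^N\le\exp\Bigl(-\frac{(1-p)^b\sqrt n}{2b^2}\Bigr)=o(1),
\]
uniformly over such pairs.

We next count the remaining pairs. Fix $x$, and use \eqref{e.sigma} to choose a path from $x$ to a vertex $z$ with $\sigma(x,z)\ge1/(nh)$. For each integer $0\le i\le1/(3\delta nh)$, let $x_i$ be the first vertex on the path with $\sigma(x,x_i)\ge3i\delta$. Then $\sigma(x,x_i)<(3i+1)\delta$. The sets $\{y:\sigma(x_i,y)<\delta\}$ are therefore disjoint, and they have equal size by transitivity. As $x_0=x$, we get
\[
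|\{y:\sigma(x,y)<\delta\}|\le3\delta nh\cdot n=o(n).
\]
Thus $\EE|\Cmax|^2\le\sum_{x,y}\PP_p(x\leftrightarrow y)=o(n^2)$, and (ii) follows.
\end{proof}

Benjamini's conjecture is a special case.

\begin{corollary}\label{c.benjamini}
For all $M>0$ and $0<\theta<1$ there is $p_0=p_0(M,\theta)<1$ with the following property. If $G_k$ are finite transitive graphs with $n_k\to\infty$ vertices and $\diam G_k\le Mn_k/\log n_k$, then $\PP_p(|\Cmax|\ge\theta n_k)\to1$ for every $p\ge p_0$.
\end{corollary}

\begin{proof}
By \eqref{e.cheeger} we have $\log n_k\le2Mn_kh(G_k)$, so Theorem~\ref{t.main}(i) applies.
\end{proof}

\begin{remark}
Replace each vertex of a long cycle by $w$ vertices, and each edge by a complete bipartite graph. The resulting graph is transitive on vertices and on edges, and its diameter is comparable to $n/w$. Here $\sigma(e)=b/(nw)$ for every edge, so \eqref{e.sigma} gives $h(G)\ge w/\diam G$. For $w$ of order $\sqrt{\log n}$, Theorem~\ref{t.main}(i) therefore applies although \eqref{e.diam} fails.
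\end{remark}

\begin{remark}
For degrees at most $\Delta$, Corollary~\ref{c.benjamini} also holds for site percolation, with $p_0$ depending on $\Delta$. To see this, mark the half-edges independently with probability $\sqrt p$. Declare an edge open if both of its halves are marked, and a vertex open if one of its half-edges is marked. Vertices are then open independently, with probability at most $1-(1-\sqrt p)^\Delta$, and the endpoints of every open edge are open.
\end{remark}

\section{Applications}\label{s.applications}

Now let $G$ be infinite, connected and locally finite. We let $\Lambda(b)$ be the supremum of the lengths of strictly increasing chains of finite, non-empty, connected sets $A_i$ with $|\partial A_i|\le b$. As before, $\Lambda(b)=1$ if there is no such set. A \emph{minimal cutset} for $x$ is a minimal set of edges whose removal leaves $x$ in a finite component. The critical parameter $p_c(G)$ is the infimum of those $p$ for which an infinite cluster has positive probability.

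\begin{lemma}\label{l.infinite}
If the sum \eqref{e.sum} is finite, then there is $K<\infty$ such that every vertex has at most $K^m$ minimal cutsets of size $m$, and lies in a finite cluster with probability at most $2K(1-p)$. In particular, $p_c(G)<1$.
\end{lemma}

\begin{proof}
Given a finite set $U\ni x$, form $G_U$ by identifying all vertices outside $U$ to one vertex $y$. In a chain as in Definition~\ref{d.chain}, the sets that omit $y$ form a chain of finite connected subsets of $G$, and so do the complements of the other sets. Hence $\Lambda_{G_U}\le2\Lambda$, and $S(G_U)$ is bounded independently of $U$.

Each minimal cutset for $x$ is a bond separating $x$ and $y$ in $G_U$ once $U$ is large enough. The cluster of $x$ lies in $U$ exactly when $x\nleftrightarrow y$ in $G_U$. Apply Theorem~\ref{t.self} and \eqref{e.peierls}, and let $U$ increase to $V$.
\end{proof}

Let $1<q<\infty$. We say that $G$ supports a \emph{pointwise $q$-Hardy inequality} if there is a constant $C_{\mathrm H}$ such that
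\begin{equation}\label{e.hardy}
|u(x)|\le C_{\mathrm H}\biggl(\sum_{e\in E}|\nabla u|(e)^q\biggr)^{1/q}
\end{equation}
for all $x\in V$ and all finitely supported $u\colon V\to\R$. Equivalently, the $q$-capacities of the vertices are bounded away from zero.

For $q=2$ this is the uniform transience assumed in \cite{EST}, and the condition becomes weaker as $q$ decreases. For $q<2$ it allows recurrent graphs in which arbitrarily large sets have a single boundary edge. An example is $\Z^2$ with larger and larger complete graphs attached by single edges. The next proof uses an average over $k$ levels, a device that is central in \cite{ELV} and goes back to Keith and Zhong \cite{KZ}.

\begin{theorem}\label{t.hardy}
Suppose that $G$ supports a pointwise $q$-Hardy inequality for some $1<q<\infty$. Then $\log\Lambda(b)\le C(q,C_{\mathrm H})\,b^{1/q}$ for all $b\in\N$. Hence the conclusions of Lemma~\ref{l.infinite} hold, and $p_c(G)<1$.
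\end{theorem}

\begin{proof}
Let $A_1\subsetneq\dots\subsetneq A_L$ be finite and non-empty, with $|\partial A_i|\le b$ and $L\ge4$. The function $v=\sum_i\mathbf 1_{A_i}$ takes each of the values $1,\dots,L$, and $\sum_e|\nabla v|(e)\le bL$. Let $k=\lfloor\log_2(L/2)\rfloor$ and
\[
\Phi(t)=\frac1k\sum_{j=1}^k\max\{0,1-2^{-j}|t|\}.
\]
Let $d\in\N$. The $j$th summand differs from its translate by $d$ at no more than $2^{j+2}$ integers, and by at most $\min\{1,2^{-j}d\}$. By Minkowski's inequality,
\begin{equation}\label{e.tent}
\biggl(\sum_{i\in\Z}|\Phi(i+d)-\Phi(i)|^q\biggr)^{1/q}\le\frac1k\sum_{j=1}^\infty2^{(j+2)/q}\min\{1,2^{-j}d\}\le\frac{C_q\,d^{1/q}}k.
\end{equation}
The last step uses $q>1$.

For each integer $i\in[L/2,L]$, the function $u_i=\Phi(v-i)$ vanishes outside $A_L$ and attains the value one. Raise \eqref{e.hardy} for $u_i$ to the power $q$ and sum over $i$. Applying \eqref{e.tent} on each edge, with $d=|\nabla v|(e)$, we obtain
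\[
\frac L2\le C_{\mathrm H}^q\sum_{e\in E}\sum_i|\nabla u_i|(e)^q\le\Bigl(\frac{C_{\mathrm H}C_q}k\Bigr)^q\,bL.
\]
Thus $k\le C_{\mathrm H}C_q(2b)^{1/q}$, which is the asserted bound.
\end{proof}

Finally we consider the isoperimetric inequality
\begin{equation}\label{e.psi}
|\partial A|\ge c\,\psi(|A|)\qquad\text{for all finite non-empty }A\subset V,
\end{equation}
where $c>0$ and $\psi\colon[1,\infty)\to[1,\infty)$ is non-decreasing and unbounded. Part (i) below is close to the recent work on the question of Benjamini and Schramm, see \cite{HST}, and we claim no priority for it. We include it because part (ii) shows that it is optimal, and hence that the summability condition in Lemma~\ref{l.infinite} cannot be relaxed. In particular, a logarithmic isoperimetric inequality does not by itself give a supercritical phase.

\begin{theorem}\label{t.psi}
Let $\psi$ be as above.
\begin{itemize}
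\item[(i)] If $\sum_j1/\psi(2^j)<\infty$, then every graph satisfying \eqref{e.psi} has $p_c<1$.
\item[(ii)] If $\sum_j1/\psi(2^j)=\infty$, $\psi(1)=1$, and $\psi(16t)\le2\psi(t)$ for all $t\ge1$, then some graph with degrees at most four satisfies \eqref{e.psi} and has $p_c=1$.
\end{itemize}
\end{theorem}

\begin{proof}
A chain of length $L$ contains a set with at least $L$ elements. So \eqref{e.psi} implies that $\log_2\Lambda(b)\le|\{j\ge0:c\psi(2^j)\le b\}|$. The sum \eqref{e.sum} is then at most $\sum_{j\ge0}2/(c\psi(2^j))$, and (i) follows from Lemma~\ref{l.infinite}.

For (ii), let $m_k=\min\{j\in\N:\psi(2^j)\ge2^k\}$ for $k\in\N$. The assumptions give $m_{k+1}\ge m_k+4$, so $L_k=2^{m_{k+1}-m_k-4}$ is a positive integer. Since $\sum_{j\ge m_1}1/\psi(2^j)\le\sum_k2^{-k}(m_{k+1}-m_k)$, we have
\begin{equation}\label{e.div}
\sum_{k=1}^\infty2^{-k}\log L_k=\infty.
\end{equation}

\vskip1mm
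\textbf{Step 1: A graph $G_0$ with $p_c=1$.}
Let $H_0$ be a single edge, whose endpoints we call its terminals. To obtain $H_k$, take a path consisting of $L_k$ double edges and replace each of the $2L_k$ edges by a copy of $H_{k-1}$. The ends of the path are the terminals of $H_k$, and they are joined by $2^k$ edge-disjoint paths. The graph $H_k$ has $2^kL_1\cdots L_k$ edges and degrees at most $2^{k+1}$. Let $G_0$ consist of $H_1,H_2,\dots$ joined in series.

Fix $p<1$, and let $f_k>0$ be the probability that the terminals of $H_k$ are not connected. Then
\[
f_k=1-(1-f_{k-1}^2)^{L_k}\ge\tfrac12\min\{1,L_kf_{k-1}^2\}.
\]
Whenever $f_k<1/2$, this yields $2^{-k}\log f_k\ge2^{-(k-1)}\log f_{k-1}+2^{-k}\log(L_k/2)$. By \eqref{e.div}, that cannot happen for all large $k$. So $f_k\ge1/2$ infinitely often, and the Borel--Cantelli lemma shows that almost surely all clusters of $G_0$ are finite.

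\vskip1mm
\textbf{Step 2: Sets with small boundary in $G_0$.}
Let $A_0$ be finite with $|\partial A_0|<2^k$. The part $H_k\cup H_{k+1}\cup\cdots$ of $G_0$ consists of copies of $H_k$ glued at their terminals. If $A_0$ contained one terminal of such a copy, it would contain the other, and hence all of the infinitely many terminals. So it contains none.

Each of the fewer than $2^k$ components of $A_0$ therefore lies in a single copy of $H_k$ or in $H_1\cup\dots\cup H_{k-1}$. The degrees in such a component are at most $2^{k+1}$, and they add up to at most $2^{k+1}L_1\cdots L_k$. Thus
\begin{equation}\label{e.deg}
\sum_{v\in A_0}\deg(v)^2\le4\cdot8^kL_1\cdots L_k\le2^{m_{k+1}+1-k}.
\end{equation}

\vskip1mm
\textbf{Step 3: Reducing the degrees.}
Replace each vertex $v$ of $G_0$ by a $\deg(v)\times\deg(v)$ square grid, and attach the edges at $v$ to distinct vertices of the top row. The resulting graph $G$ has degrees at most four. An infinite cluster in $G$ projects to one in $G_0$, so $p_c(G)=1$.

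Let $A$ be a finite non-empty set of vertices of $G$, and let $\beta_v$ be the number of edges of $\partial A$ within the grid of $v$. If $\beta_v<\deg(v)$, then some row and some column contain no edge of $\partial A$, and all such rows and columns lie on the same side of $\partial A$. Let $A_0$ be the set of those $v$ for which $\beta_v<\deg(v)$ and this side is $A$.

Call a vertex in the grid of $v$ exceptional if its membership in $A$ differs from that of $v$ in $A_0$. Whether or not $\beta_v<\deg(v)$, the exceptional vertices are confined to at most $\beta_v$ rows and at most $\beta_v$ columns. So there are at most $\beta_v^2$ of them, and at most $\beta_v$ lie in the top row. It follows that
\[
|\partial A_0|\le|\partial A|\qquad\text{and}\qquad|A|\le|\partial A|^2+\sum_{v\in A_0}\deg(v)^2.
\]
Choose $k\ge3$ with $|\partial A|<2^k\le8|\partial A|$. Since $m_{k+1}\ge4k+1$, inequality \eqref{e.deg} gives $|A|\le2^{m_{k+1}-1}$. Therefore $\psi(|A|)<2^{k+1}\le16|\partial A|$, and \eqref{e.psi} holds with $c=1/16$.
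\end{proof}

\end{document}
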